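\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\title{Flatness of reflectionless measures in codimension one\\ and stationary $p$-subharmonic functions in space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the Lipschitz $p$-subharmonic functions, $1<p<\infty$, that are stationary under inner variations. The Riesz measure of such a function is carried by a real analytic hypersurface, and a function of this kind on all of $\R^n$ depends on only one variable. Taking $p=2$, we deduce that a nonzero measure of $(n-1)$-dimensional growth which is reflectionless for the Riesz transform is a constant multiple of $H^{n-1}$ on a hyperplane. This settles the codimension one case of the classification problem of Jaye and Nazarov in every dimension, with no lower bound assumed on the measure.
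\end{abstract}

\section{Introduction}

Fix $n\ge2$ and $1<p<\infty$. Points of $\R^n$ are written $x=(x',x_n)$, the last coordinate vector is $e_n$, and $\nabla'$ is the gradient in $x'$. We use $\lan\cdot,\cdot\ran$ for the inner product, $B(x,r)$ for an open ball, and $\fint$ for a mean value. Hausdorff measure $H^{n-1}$ is normalized to agree with area on hyperplanes. For $\xi\in\R^n$ put
\[
A(\xi)=|\xi|^{p-2}\xi,\qquad T(\xi)=\xi\otimes A(\xi)-\tfrac1p|\xi|^pI .
\]

Let $u$ be locally Lipschitz in an open set $O\subset\R^n$. We call $u$ \emph{stationary} if there is a nonnegative Radon measure $\mu$ on $O$ such that, for all $\phi\in C_0^\infty(O)$,
\begin{equation}\label{eq}
\int\lan A(\nabla u),\nabla\phi\ran\,dx=-\int\phi\,d\mu
\end{equation}
and
\begin{equation}\label{stat}
\int T(\nabla u)\nabla\phi\,dx=0 .
\end{equation}
The first condition says that $u$ is $p$-subharmonic with Riesz measure $\mu$. The second says that the $p$-energy of $u$ is critical under deformations of the independent variable. For smooth $u$ one has $\dv T(\nabla u)=\mu\nabla u$, so \eqref{stat} is a weak way of saying that the charge $\mu$ feels no force. If $h$ is $p$-harmonic then $h$ is stationary, and so is $|h|$, because $T$ is even. Our first result shows that, away from the zeros of the gradient, there are no other examples.

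\begin{theorem}\label{T1}
Let $u$ be stationary in $O$. Then $|\nabla u|$ agrees almost everywhere with a continuous function $f$, and the following hold.
\begin{itemize}
\item[(a)] If $f(x)>0$, then near $x$ either $u$ is $p$-harmonic, or $u=u(x)+|h|$ where $h$ is $p$-harmonic and $\nabla h\ne0$.
\item[(b)] The set $\Gamma=\supp\mu\cap\{f>0\}$ is a real analytic hypersurface, and $\mu=2f^{p-1}H^{n-1}|_\Gamma$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
If $u$ is stationary in $\R^n$ and $\nabla u$ is bounded, then either $u$ is affine, or $u(x)=a|\lan x,e\ran-d|+b$ for some unit vector $e$ and constants $a>0$, $b$, $d$.
\end{theorem}

The main application is to the Riesz kernel $K(x)=x/|x|^n$. Let $\mu$ be a nonnegative measure on $\R^n$ with
\begin{equation}\label{growth}
\mu(B(x,r))\le\La r^{n-1}\quad\text{for all }x\in\R^n,\ r>0 .
\end{equation}
Following Jaye and Nazarov \cite{JN1,JN2}, we say that $\mu$ is \emph{reflectionless} if its Riesz transform is constant on its support in the weak sense. Explicitly,
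\begin{equation}\label{refl}
\lim_{R\to\infty}\int_{B(0,R)}\int_{B(0,R)}K(x-y)\,(\phi(x)-\phi(y))\,d\mu(x)\,d\mu(y)=0
\end{equation}
for every $\phi\in C_0^\infty(\R^n)$ with $\int\phi\,d\mu=0$. The double integrals converge absolutely by \eqref{growth}. Area on a hyperplane is the standard example.

\begin{corollary}\label{C1}
A nonzero reflectionless measure satisfying \eqref{growth} is a constant multiple of $H^{n-1}$ restricted to a hyperplane.
\end{corollary}

Jaye and Nazarov posed the problem of describing the reflectionless measures of $s$-dimensional growth for the $s$-dimensional Riesz transform. One expects only the zero measure when $s$ is not an integer, and flat measures when it is. They showed in \cite{JN2} that rigidity of this kind has strong geometric consequences for every measure with bounded Riesz transform. The planar case $s=1$ was treated in \cite{JN0}. For nonexistence results when $0<s<1$ and when $n-1<s<n$ see \cite{PT,JN2,JNRT}. As far as we know, the case $s=n-1$ has remained open for every $n\ge3$, even for Ahlfors regular measures.

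For measures with bounded Riesz transform a great deal is known. Nazarov, Tolsa and Volberg \cite{NTV1,NTV2} proved rectifiability in codimension one, D\k{a}browski and Tolsa \cite{DT} characterized these measures, and the David--Semmes problem in higher codimension is answered in the recent preprint \cite{OA}. These theorems give rectifiability or square function bounds. They do not distinguish a hyperplane from a smooth curved graph, and we do not use them.

When $n=p=2$, condition \eqref{stat} says that $(u_{x_1}-iu_{x_2})^2$ is holomorphic. This fact underlies the structure theory of critical measures \cite{MR} and of limiting Ginzburg--Landau vorticities \cite{SS,Ro}, and it has no counterpart in space. For $p=2$ and any $n$, results like Theorem \ref{T1} are known for segregated systems, in which $u$ is assumed to vanish on $\supp\mu$; see \cite{CL,TT}. That assumption makes Almgren's frequency monotone. Here we do not know beforehand that $u$ is constant on any piece of $\supp\mu$, and we use no monotonicity formula.

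One ingredient of our proof is a truncated subsolution, as in the work of Akman, Lewis and Vogel \cite{ALV} on the dimension of $p$-harmonic measure. If $h$ is $p$-harmonic and $\nabla h\neq0$, then each derivative $\zeta=h_{x_k}$ solves
\begin{equation}\label{L}
L\zeta=\dv(b\nabla\zeta)=0,\qquad b=DA(\nabla h)=|\nabla h|^{p-4}\big[(p-2)\nabla h\otimes\nabla h+|\nabla h|^2I\big].
\end{equation}
In \cite{ALV} the inequality $L\log|\nabla h|\ge0$, valid for $p\ge n$, is used as follows. Truncating from below gives a weak subsolution which ignores the set where $L$ degenerates. Once the gradient is bounded above, this subsolution prevents it from being small on most of the measure. We use a similar device with $|\nabla h|$ in place of its logarithm. Since $|\xi|$ is convex, \eqref{L} gives
\begin{equation}\label{sub}
L|\nabla h|\ge0\quad\text{where }\nabla h\ne0,\text{ for every }p .
\end{equation}
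Both $b$ and $|\nabla h|$ are unchanged when $h$ is replaced by $-h$. So \eqref{sub} continues to hold \emph{across} the support of $\mu$, wherever $u=\text{const}+|h|$. The truncated subsolution then spreads near-maximality of the gradient from one point to most of a ball, and this forces $u$ to be almost flat.

The other ingredient is a regularity theorem for almost flat $u$ whose slope is almost maximal. The difficulty is that $\mu$ might occupy a thin layer rather than a single sheet. To exclude this we use the upper bound on the gradient to give a sign to one entry of $T$, much as Modica's estimate \cite{Mo} is used for phase transitions. Lemma \ref{collapse} is a nonlinear relative of the collapse lemma of \cite{JN1}, and passing to a limit with extremal gradient is an idea from \cite{JN2}.

Section \ref{S2} contains estimates for stationary functions and two rigidity lemmas. In section \ref{S3} we prove the regularity theorem and deduce Theorems \ref{T1}, \ref{T2} and Corollary \ref{C1}. Section \ref{S4} gives examples and says what is left open.

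\section{Basic Estimates for Stationary Functions}\label{S2}

Constants $c\ge1$ depend only on $p$ and $n$ unless we say otherwise, and may change from line to line. Stationarity is preserved by rigid motions and dilations of $\R^n$, by adding constants, and by multiplying by positive constants. The first lemma collects standard facts; see \cite{Di,Le83,To} for (a), and \cite{Le77,GT} for (b).

\begin{lemma}\label{reg}
Let $h$ be $p$-harmonic in $B(x,r)$.
\begin{itemize}
\item[(a)] For some $\alpha=\alpha(p,n)>0$, in $B(x,3r/4)$ the function $\nabla h$ is bounded by $cr^{-1}\osc h$ and has $C^\alpha$ seminorm at most $cr^{-1-\alpha}\osc h$.
\item[(b)] The function $h$ is real analytic where $\nabla h\ne0$. If $1/2\le|\nabla h|\le3$ in $B(x,r)$, then every solution of $L\zeta=0$ there satisfies
\[
\sup_{B(x,r/2)}(|\zeta|+r|\nabla\zeta|)\le c\fint_{B(x,r)}|\zeta|\,dy .
\]
\end{itemize}
\end{lemma}

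By (a), a $p$-harmonic function on $\R^n$ with bounded gradient is affine. By (a) and interpolation, if $|e|=1$ and $\omega\le1$, then
\begin{equation}\label{interp}
\osc_{B(x,r)}(h-\lan e,\cdot\ran)\le\omega r\quad\Longrightarrow\quad|\nabla h-e|\le c\,\omega^{\alpha/(1+\alpha)}\ \text{ in }B(x,2r/3).
\end{equation}
We also recall that
\begin{equation}\label{mono}
|\xi-z|^2\le c\,\lan A(\xi)-A(z),\xi-z\ran\quad\text{when }|\xi|\le2,\ 1/2\le|z|\le3 .
\end{equation}

\begin{lemma}\label{comp}
Let $u,v$ be stationary in $B(0,1)$, with $|\nabla u|,|\nabla v|\le2$ and $|u-v|\le\ep$. Then
\[
\int_{B(0,7/8)}\lan A(\nabla u)-A(\nabla v),\nabla u-\nabla v\ran\,dx\le c\,\ep .
\]
If a uniformly Lipschitz sequence of stationary functions converges locally uniformly, then the gradients converge in $L^2_{\rm loc}$ and the limit is stationary.
\end{lemma}

\begin{proof}
By \eqref{eq}, both Riesz measures give mass at most $c$ to $B(0,15/16)$. Test the difference of the two equations with $(u-v)\phi$, where $\phi$ is a cutoff supported in that ball. This gives the inequality. Since $A$ is strictly monotone, the gradients of a convergent sequence are locally Cauchy in measure. They are also bounded, so we can pass to the limit in \eqref{eq} and \eqref{stat}.
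\end{proof}

\begin{lemma}\label{collapse}
Given $0<\de\le1/2$ there is $\ep=\ep(\de,p,n)>0$ with the following property. Let $u$ be stationary in $B(x,r)$ with $|\nabla u|\le2$, and suppose $\osc_{B(x,r)}(u-\lan e,\cdot\ran)\le\ep r$ for a unit vector $e$. Then $\mu(B(x,r/2))=0$ and $|\nabla u-e|\le\de$ in $B(x,r/2)$.
\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$. By Lemma \ref{comp} and \eqref{mono}, $\int_{B(0,7/8)}|\nabla u-e|^2\,dx\le c\ep$. Fix $y\in B(0,3/4)$, and for $t\le1/8$ put
\[
B_t=B(y,t),\qquad z_t=\fint_{B_t}\nabla u\,dx,\qquad E(t)=\fint_{B_t}|\nabla u-z_t|^2\,dx .
\]
Suppose that $\fint_{B_t}|\nabla u-e|^2\,dx\le\gamma$, where $\gamma$ is a small constant to be chosen. With $z=z_t$ let
\[
S(\xi)=(\xi-z)\otimes(A(\xi)-A(z))-\big(\tfrac1p|\xi|^p-\tfrac1p|z|^p-\lan A(z),\xi-z\ran\big)I .
\]
Then $|S(\xi)|\le c|\xi-z|^2$ for $|\xi|\le2$. Taking divergences row by row, \eqref{eq} and \eqref{stat} give $\dv S(\nabla u)=-z\mu$. Testing with a cutoff, we obtain
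\begin{equation}\label{force}
|z_t|\,\mu(B_{t/2})\le c\,t^{n-1}E(t).
\end{equation}

Poincar\'e's inequality and the Lipschitz bound give $\osc_{B_t}(u-\lan e,\cdot\ran)\le\omega t$ with $\omega=c\gamma^{1/(n+2)}$. Let $h$ be $p$-harmonic in $B_{t/2}$ with boundary values $u$. By the comparison principle, $0\le h-u\le\omega t$ and $\osc(h-\lan e,\cdot\ran)\le\omega t$. If $\gamma$ is small, \eqref{interp} gives $|\nabla h-e|\le1/2$ in $B_{t/4}$. Hence, by \eqref{mono} and \eqref{force},
\[
\int_{B_{t/4}}|\nabla u-\nabla h|^2\,dx\le c\int_{B_{t/2}}(h-u)\,d\mu\le c\,\omega\,t^nE(t).
\]
Applying Lemma \ref{reg}(b) to the components of $\nabla h-z_t$, we find for $\ka<1/8$ that
\begin{equation}\label{decay0}
E(\ka t)\le c(\ka^2+\ka^{-n}\omega)E(t).
\end{equation}
Choose $\ka$, and then $\gamma$, so that the right side is at most $\ka^{3/2}E(t)$.

Since $|z_{\ka t}-z_t|\le\ka^{-n/2}E(t)^{1/2}$, induction shows that for small $\ep$ the assumption on $B_t$ holds at every $t=\ka^j/8$. Thus $E(t)\le ct^{3/2}$, and \eqref{force} gives $\mu(B(y,t))\le ct^{n+1/2}$ for all small $t$, uniformly in $y\in B(0,3/4)$. A covering by small balls shows that $\mu(B(0,3/4))=0$. The gradient bound now follows from \eqref{interp}.
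\end{proof}

For the rest of this section $u$ is stationary in $\R^n$ and $|\nabla u|\le1$. Let $I'$ be the identity matrix of order $n-1$, and put
\[
P=(1-\tfrac1p)(1-|\nabla u|^p)+|\nabla u|^{p-2}|\nabla'u|^2,\qquad
Q=\tfrac1p(1-|\nabla u|^p)I'+|\nabla u|^{p-2}\nabla'u\otimes\nabla'u .
\]
Then $P\ge0$, the matrix $Q$ is nonnegative, and $|Q|\le cP$. Moreover $P=0$ exactly where $\nabla u=\pm e_n$. The entries of $T(\nabla u)$ are $T_{nn}=1-\frac1p-P$ and $T_{ij}=Q_{ij}-\frac1p\de_{ij}$ for $i,j<n$. Eliminating the entries $T_{in}=T_{ni}$ from \eqref{stat}, we obtain
\begin{equation}\label{PQ}
\int\Big(P\,\phi_{x_nx_n}+\sum_{i,j<n}Q_{ij}\,\phi_{x_ix_j}\Big)dx=0\quad\text{for all }\phi\in C_0^2(\R^n).
\end{equation}
On a ball where $P=0$ a.e., $u$ is a function of $x_n$ with slopes $\pm1$, and it is convex by \eqref{eq}. So if $P=0$ a.e.\ in $\R^n$, then $u$ is $\pm x_n+b$ or $|x_n-d|+b$. In that case we say that $u$ is \emph{flat}.

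\begin{lemma}\label{rigid}
If $\nabla u=e_n$ in some ball, then $u$ is flat.
\end{lemma}

\begin{proof}
Let $Z$ be the largest open set in which $P=0$ a.e. We first show that $Z$ is a union of vertical lines. Suppose $B(0,2r)\subset Z$ and $H\ge r$. Let
\[
g=r^2-|x'|^2-r^2x_n/H,\qquad\phi=\chi(x_n)\max(g,0)^N,
\]
where $\chi$ is smooth, $\chi=0$ on $(-\infty,-r]$ and $\chi=1$ on $[0,\infty)$. The part of $\supp\phi$ in $\{x_n\le0\}$ lies in $B(0,2r)$. On $\{x_n>0,\ g>0\}$ the integrand in \eqref{PQ} is at least
\[
Ng^{N-2}\big((N-1)r^4H^{-2}-cr^2\big)P .
\]
Taking $N$ large, we conclude that this set is contained in $Z$. Since $H$ is arbitrary, $Z$ contains the positive $x_n$ axis. The negative axis is handled by symmetry.

Now let the given ball be centered at $0$, and let $u(0)=0$. The $x_n$ axis lies in $Z$, so $u$ is convex along it, and $u(te_n)=t$ for $t\ge0$. The Lipschitz bound gives $t-|x-te_n|\le u(x)\le|x|$. Letting $t\to\infty$ we get $x_n\le u(x)\le|x|$. Hence $0\le u-x_n\le\tau^2t$ in $B(te_n,\tau t)$ when $\tau\le1/2$.

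For a small fixed $\tau$, Lemma \ref{collapse} shows that $u$ is $p$-harmonic in $B(te_n,\tau t/2)$, with $|\nabla u-e_n|\le1/2$. There $1-u_{x_n}$ is a nonnegative solution of \eqref{L} vanishing at the center, so it vanishes identically. These balls therefore lie in $Z$. Every vertical line meets one of them, so $Z=\R^n$.
\end{proof}

We write $\varrho(\xi,z)=\min(|\xi-z|,|\xi+z|)$. This is a metric on $\R^n$ modulo sign.

\begin{lemma}\label{liou}
If $\fint_{B(0,R)}\varrho(\nabla u,e_n)^2\,dx\le M/R$ for some $M$ and all $R\ge1$, then $u$ is flat.
\end{lemma}

\begin{proof}
If $\mu=0$, then $u$ is affine and the claim is clear. So let $\mu\ne0$. By Lemma \ref{comp}, every limit of $u(Rx)/R$ as $R\to\infty$ is flat. By Lemma \ref{collapse} it is not affine near $0$, so it equals $|x_n|$. Using Lemma \ref{collapse} again, we see that for each $\tau>0$
\begin{equation}\label{cone}
u\text{ is $p$-harmonic for large }|x|\text{ in }\{\pm x_n>\tau|x|\},\text{ and }\nabla u\to\pm e_n\text{ there as }|x|\to\infty .
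\end{equation}

Suppose that $P$ is not zero a.e. Fix a continuous $\phi_0$ with $1_{B(0,1)}\le\phi_0\le1_{B(0,2)}$, and let $m(R)=R^{-n}\int P(x)\phi_0(x/R)\,dx$. Since $P\le c\varrho(\nabla u,e_n)$, we have $m(R)=O(R^{-1/2})$. So there are $R_k\to\infty$ such that $m_k=m(R_k)>0$ and
\begin{equation}\label{slow}
m(R)\le m_k(R/R_k)^{-1/4}\quad\text{for all }R\ge R_k .
\end{equation}
Along a subsequence, $m_k^{-1}P(R_kx)\,dx$ and $m_k^{-1}Q(R_kx)\,dx$ converge weakly to measures $\pi$ and $q$. These satisfy \eqref{PQ}, together with
\[
|q|\le c\pi,\qquad\int\phi_0\,d\pi=1,\qquad\pi(B(0,R))\le R^{n-1/4}\ \text{ for }R\ge1 .
\]
Test the equation with $\tau^2\chi(x_n/\tau)g(x')$, where $\chi$ and $g$ are smooth with compact support and $\chi''(0)=1$. Letting $\tau\to0$ shows that $\pi$, and hence $q$, gives no mass to $\{x_n=0\}$.

Next let $F$ be a compact subset of $\{x_n>0\}$. In this paragraph constants $C$ may depend on $F$. For large $k$, the upward vertical rays from $R_kF$ lie well inside a region as in \eqref{cone}. There $v=1-u_{x_n}$ solves \eqref{L}, and $0\le v\le cP$. By Lemma \ref{reg}(b) and \eqref{slow}, on these rays
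\[
|\nabla v(x)|\le C|x|^{-1}m_k(|x|/R_k)^{-1/4}.
\]
Now $\partial_{x_n}\nabla'u=-\nabla'v$, and $\nabla'u\to0$ along each ray. Integrating, we get $|\nabla'u|\le Cm_k$ on $R_kF$. Thus $m_k^{-1}|\nabla'u(R_kx)|^2\to0$ uniformly on $F$. The same holds in the lower half space.

By the definitions of $P$ and $Q$, it follows that $q=(p-1)^{-1}\pi I'$ off $\{x_n=0\}$, and therefore everywhere. So $\pi$ is a nonnegative solution of
\[
(p-1)\pi_{x_nx_n}+\sum_{i<n}\pi_{x_ix_i}=0\quad\text{in }\R^n .
\]
By Liouville's theorem $\pi$ is a constant multiple of Lebesgue measure. Its growth bound forces $\pi=0$, which contradicts $\int\phi_0\,d\pi=1$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S3}

Call $x$ a \emph{regular point} of a stationary function $u$ if, near $x$, either $u$ is $p$-harmonic or $u=\text{const}+|h|$ with $h$ $p$-harmonic and $\nabla h\ne0$. Other points are \emph{singular}. The regular points form an open set, on which $|\nabla u|$ has a continuous representative $f$. Both theorems will be deduced in section \ref{S32} from the following proposition.

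\subsection{Proof of Proposition \ref{P1}}

\begin{proposition}\label{P1}
There is $\ep=\ep(p,n)>0$ such that, if $u$ is stationary in $B(0,4)$ and
\begin{equation}\label{hyp}
|\nabla u|\le1+\ep,\qquad\big|u-|x_n|\big|\le\ep\quad\text{in }B(0,4),
\end{equation}
then every point of $B(0,1/4)$ is regular.
\end{proposition}

We use small constants $\ka,\de,\eta$, which are chosen in this order and depend only on $p,n$. Let $\Sigma=\supp\mu$ and $r_0=1/100$. For $y\in\Sigma\cap\bar B(0,2)$ and $0<s\le1$ put
\[
\beta(y,s)=s^{-1}\max_{z\in\bar B(y,s)}\big|u(z)-u(y)-|z_n-y_n|\big| .
\]
Given $\de$, we choose $\eta$ so small that $\beta(y,s)\le\eta$ implies the following for all $z\in B(y,s/2)$.
\begin{itemize}
\item[(i)] If $|z_n-y_n|\ge\de s/8$, then $z\notin\Sigma$ and $|\nabla u(z)-\sgn(z_n-y_n)e_n|\le\de$.
\item[(ii)] If $z_n=y_n$, then $B(z,\de s)$ meets $\Sigma$.
\end{itemize}
Statement (i) is Lemma \ref{collapse} in $B(z,\de s/8)$. Statement (ii) holds because, by Lemma \ref{reg}(a), a $p$-harmonic function cannot be uniformly very close to $|x_n|$ on a ball centered at $0$.

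Let $\rho(y)$ be the largest $s\in(0,1]$ with $\beta(y,s)\ge\eta$, and put $\rho(y)=0$ if there is none. The function $\rho$ is upper semicontinuous. By \eqref{hyp} and Lemma \ref{collapse}, $|y_n|\le c\ep$ on $\Sigma\cap\bar B(0,2)$. Hence $\beta(y,s)\le c\ep/s$, and
\begin{equation}\label{rho}
\rho(y)\le c\ep/\eta .
\end{equation}
Our main task is to show that $\rho$ vanishes. We begin with the geometry above the scale $\rho$.

\begin{lemma}\label{graph}
Let $x\in\Sigma\cap B(0,1)$ and $0\le t\le r\le r_0$, with $r>0$. Suppose $\rho\le t$ on $\Sigma\cap\bar B(x,4r)$. Then there is a $\de$-Lipschitz function $\psi$ on $\R^{n-1}$ with $|\psi(x')-x_n|\le\de t$ and the following property. If $z\in B(x,r)$ and $|z_n-\psi(z')|>3t$, then $z\notin\Sigma$ and
\[
|\xi(z)-e_n|\le\de,\qquad\text{where }\ \xi(z)=\sgn(z_n-\psi(z'))\,\nabla u(z).
\]
\end{lemma}

\begin{proof}
Let $\Sigma'=\Sigma\cap\bar B(x,4r)$. For distinct $y,z\in\Sigma'$, apply (i) with $s=3\max(|y-z|,t)$. This gives $|y_n-z_n|\le\de(|y'-z'|+t)$. So the function
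\[
\psi(z')=\min_{y\in\Sigma'}(y_n+\de|y'-z'|)
\]
satisfies $|\psi(y')-y_n|\le\de t$ on $\Sigma'$.

Given $z\in B(x,r)$, let $y$ be a nearest point of $\Sigma$ and let $d=|z-y|$. Then $y\in\Sigma'$ and $|\psi(z')-y_n|\le\de(d+t)$. If $d\le t$, it follows that $|z_n-\psi(z')|\le3t$. If $d>t$, take $s=4d$. Applying (ii) at $(z',y_n)$ gives $d\le|z_n-y_n|+4\de d$, so $|z_n-y_n|\ge d/2$. Thus $z_n-y_n$ and $z_n-\psi(z')$ have the same sign, and (i) finishes the proof.
\end{proof}

We measure the oscillation of the gradient modulo sign by
\[
\E(x,r)=\min_{z\in\R^n}\fint_{B(x,r)}\varrho(\nabla u,z)^2\,dy,
\]
and we let $z(x,r)$ be a minimizer with nonnegative last coordinate.

\begin{lemma}\label{excess}
If $\ka$ and $\de$ are suitably chosen, then under the assumptions of Lemma \ref{graph}
\[
\E(x,\ka r)\le\ka\,\E(x,r)+c\,t/r .
\]
\end{lemma}

\begin{proof}
Take $x=0$ and $r=1$ by rescaling. Since $\E$ is bounded, we may assume $t\le\de^2$. Until the last line, $c$ is independent of $\ka$ and $\de$, and we take $\de\le\ka$.

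The layer $N=\{y\in B(0,1):|y_n-\psi(y')|\le3t\}$ has volume at most $ct$. By Lemma \ref{graph}, $z=z(0,1)$ satisfies $|z-e_n|\le c\de$. So, with $w=\xi-z$, we have $\varrho(\nabla u,z)=|w|$ off $N$, and
\begin{equation}\label{w}
\int_{B(0,1)}|w|^2\,dy\le c\,(\E(0,1)+t).
\end{equation}
Because $T$ is even,
\[
T(\nabla u)-T(z)=T(\xi)-T(z)=DT(e_n)[w]+O(\de|w|+1_N),
\]
and the left side is divergence free. Here
\[
DT(e_n)[w]=w\otimes e_n+e_n\otimes w+(p-2)w_n\,e_n\otimes e_n-w_nI .
\]

We straighten the graph by the volume preserving map $\Phi(y)=(y',y_n+\psi(y'))$, for which $D\Phi=I+O(\de)$. In $B(0,1/2)$ put
\[
W=(D\Phi)^t\,(w\circ\Phi)=\sgn(y_n)\nabla(u\circ\Phi)-\nabla\lan z,\Phi\ran .
\]
Then $|W-w\circ\Phi|\le c\de|w\circ\Phi|$. The second expression for $W$ shows that
\begin{equation}\label{curl}
\partial_iW_j-\partial_jW_i=0\quad\text{for }i,j<n,
\end{equation}
since the sign depends only on $y_n$. Testing \eqref{stat} with the Lipschitz functions $\phi\circ\Phi^{-1}$ and changing variables, we obtain
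\begin{equation}\label{system}
\partial_nW_i-\partial_iW_n=\dv G_i\ \ (i<n),\qquad\sum_{i<n}\partial_iW_i+(p-1)\partial_nW_n=\dv G_n,
\end{equation}
where $|G_i|\le c(\de|w|+1_N)\circ\Phi$ for $1\le i\le n$.

Let $L_0=\sum_{i<n}\partial_i^2+(p-1)\partial_n^2$. By \eqref{curl} and \eqref{system}, each $L_0W_k$ is a linear combination of second derivatives of components of the $G_i$. Extend the $G_i$ by zero and use the Fourier transform. This gives $W=W^0+W^1$ in $B(0,1/2)$, where $L_0W^0=0$ and $\|W^1\|_2\le c\sum\|G_i\|_2$. Interior estimates for $W^0$ and \eqref{w} now yield
\[
\int_{B(0,2\ka)}|w\circ\Phi-W^0(0)|^2\,dy\le c(\ka^{n+2}+\de^2)(\E(0,1)+t)+ct .
\]
Since $B(0,\ka)\subset\Phi(B(0,2\ka))$, we may use $z+W^0(0)$ as a competitor to get
\[
\E(0,\ka)\le c(\ka^2+\ka^{-n}\de^2)\E(0,1)+c\ka^{-n}t .
\]
Finally choose $\ka$, and then $\de$, so that the first coefficient is at most $\ka$.
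\end{proof}

\begin{lemma}\label{zero}
If $\ep$ is small enough, then $\rho=0$ on $\Sigma\cap B(0,1/2)$.
\end{lemma}

\begin{proof}
Suppose $\rho(x^0)>0$ for some $x^0\in\Sigma\cap B(0,1/2)$. Let $x$ maximize
\[
\rho(y)^{1/2}-\ep^{1/4}|y-x^0|
\]
over $\Sigma\cap\bar B(0,2)$, and put $\rho_*=\rho(x)$. Then $\rho_*>0$. By \eqref{rho}, $|x-x^0|\le c\ep^{1/4}$, so $x\in B(0,1)$ for small $\ep$. By maximality,
\[
\rho(y)\le2\rho_*+2\ep^{1/2}|y-x|^2\quad\text{on }\Sigma\cap\bar B(0,2).
\]
Lemma \ref{excess} therefore gives, for $r\le r_0$,
\[
\E(x,\ka r)\le\ka\,\E(x,r)+c(\rho_*/r+\ep^{1/2}r).
\]
(If $2\rho_*+32\ep^{1/2}r^2>r$, this holds simply because $\E$ is bounded.)

By Lemma \ref{comp} and \eqref{mono}, $\fint_{B(x,r_0)}\varrho(\nabla u,e_n)^2\,dy\le c\ep$. Iterating from $r_0$, we get
\[
\E(x,r)\le c(\ep^{1/2}r^{1/2}+\rho_*/r).
\]
Also $\varrho(z(x,r),z(x,\ka r))\le c\,\E(x,r)^{1/2}$. Summing these increments over the scales between $r$ and $r_0$ gives
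\begin{equation}\label{drift}
\fint_{B(x,r)}\varrho(\nabla u,e_n)^2\,dy\le c(\ep^{1/2}+\rho_*/r)\quad\text{for }\rho_*\le r\le r_0 .
\end{equation}

If the lemma is false, all this applies to a sequence of functions with $\ep\to0$, and then $\rho_*\to0$ by \eqref{rho}. A subsequence of the functions $(u(x+\rho_*y)-u(x))/\rho_*$ converges to a stationary function $U$ on $\R^n$, with $U(0)=0$ and $|\nabla U|\le1$. By \eqref{drift} and Lemma \ref{liou}, $U$ is flat. Since $x\in\Sigma$, Lemma \ref{collapse} shows that $U$ is not affine near $0$. Hence $U=|y_n|$. This contradicts $\beta(x,\rho_*)\ge\eta$.
\end{proof}

We can now finish the proof of Proposition \ref{P1}. Points outside $\Sigma$ are regular, so let $x\in\Sigma\cap B(0,1/4)$. Apply Lemma \ref{graph} with $r=r_0$ and $t=0$. In $B(x,r_0)$, the set $\Sigma$ lies on the graph of $\psi$, and $|\xi-e_n|\le\de$ off the graph. In fact $\Sigma$ is the whole graph there, since $\nabla u$ is discontinuous at each point of the graph.

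Lemma \ref{excess} with $t=0$ gives
\[
\fint_{B(y,r)}|\xi-z(y,r)|^2\,dx=\E(y,r)\le cr\quad\text{for }y\in\Sigma\cap B(x,r_0/2),\ r\le r_0/2 .
\]
Hence $z(y,r)$ converges as $r\to0$ to a continuous function $z(y)$, with $|z(y,r)-z(y)|\le cr^{1/2}$. Let $\hat y$ be a point near $x$ at distance $d>0$ from $\Sigma$, and let $y$ be a nearest point of $\Sigma$. Lemma \ref{reg}(b) in $B(\hat y,d)$ gives $|\xi(\hat y)-z(y)|\le cd^{1/2}$. So $\xi$ extends continuously across the graph near $x$.

The gradient of $u$ tends to $\xi$ from above the graph and to $-\xi$ from below. Computing the derivative of $u(y',\psi(y'))$ from each side, we see that it equals its own negative almost everywhere. Thus $u=u(x)$ on the graph near $x$. It follows that
\[
h(y)=\sgn(y_n-\psi(y'))\,(u(y)-u(x))
\]
is of class $C^1$ near $x$, with $\nabla h=\xi$. The continuous field $A(\nabla h)$ is divergence free off a Lipschitz graph, so $h$ is $p$-harmonic. As $h_{x_n}>0$, we have $u=u(x)+|h|$, and $x$ is regular. \qed

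\subsection{Proof of Theorems \ref{T1} and \ref{T2}}\label{S32}

Near a regular point with $f>0$ we have $\nabla u=\pm\nabla h$ a.e., for a $p$-harmonic function $h$ with $\nabla h\neq0$. Hence $f$ and $b=DA(\nabla u)$ are smooth there, even at points of $\supp\mu$. By \eqref{sub},
\begin{equation}\label{Lf}
Lf=\dv(b\nabla f)\ge0\quad\text{at regular points with }f>0 .
\end{equation}
We now use a truncation like that of \cite{ALV} to keep singular points away from points where the gradient is nearly maximal.

\begin{proposition}\label{P2}
There are $\sigma\in(0,1/2)$ and $R>1$, depending only on $p,n$, with the following property. Let $u$ be stationary in $B(y,Rr)$ with $|\nabla u|\le1$. If $y$ is regular and $f(y)\ge1-\sigma$, then every point of $B(y,r)$ is regular.
\end{proposition}

\begin{proof}
Suppose not, and rescale by the distance from $y$ to the singular set. We obtain stationary functions $u_k$ on $B(0,k)$ with $u_k(0)=0$, $|\nabla u_k|\le1$ and $f_k(0)\to1$. Each $u_k$ is regular throughout $B(0,1)$ and has a singular point on $\partial B(0,1)$.

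Let $b_k=DA(\nabla u_k)$ where $f_k>1/2$, and $b_k=I$ elsewhere. These matrices are uniformly elliptic. By \eqref{Lf}, the locally Lipschitz function $\max(f_k,1/2)$ is a weak subsolution of $\dv(b_k\nabla\zeta)=0$ in $B(0,1)$. So $v_k=1-\max(f_k,1/2)$ is a nonnegative supersolution, and $v_k(0)\to0$. The weak Harnack inequality \cite[Theorem 8.18]{GT} shows that $f_k\to1$ in measure on $B(0,1/2)$.

By Lemma \ref{comp}, a subsequence converges to a stationary function $U$ on $\R^n$ with $|\nabla U|\le1$, and $|\nabla U|=1$ a.e.\ in $B(0,1/2)$. Take a point where $U$ is differentiable with unit gradient, which we may assume is $e_n$. By Lemma \ref{collapse}, $U$ is $p$-harmonic near this point. The strong maximum principle for $1-U_{x_n}$ then gives $\nabla U=e_n$ nearby. So $U$ is flat, by Lemma \ref{rigid}.

For large $k$, Proposition \ref{P1} applies to $u_k$ near the hyperplane on which $U$ is not smooth, if there is one. Lemma \ref{collapse} applies away from it. Thus $u_k$ has no singular point in $\bar B(0,1)$, a contradiction.
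\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $x$ be singular, and put $\ell=\lim_{r\to0}\|\nabla u\|_{L^\infty(B(x,r))}$. We claim that $\ell=0$. Otherwise choose $r$ so small that $M=\|\nabla u\|_{L^\infty(B(x,(R+1)r))}$ satisfies $(1-\sigma)M<\ell$. There is a point $y\in B(x,r)$ at which $u$ is differentiable and $|\nabla u(y)|>(1-\sigma)M$. Lemma \ref{collapse}, applied to $u/|\nabla u(y)|$, shows that $y$ is regular. Proposition \ref{P2}, applied to $u/M$, then shows that $x$ is regular. This proves the claim.

Extend $f$ by zero to the singular set. By the claim, $f$ is continuous in $O$ and equals $|\nabla u|$ a.e., and every point with $f>0$ is regular. This proves (a). It also shows that $\Gamma$ is an analytic hypersurface and that $\mu=2f^{p-1}H^{n-1}|_\Gamma$ on $\{f>0\}$.

It remains to prove that $\mu(\{f=0\})=0$. Let $\phi\in C_0^\infty(O)$ and $\theta=\min(1,p-1)$. Multiply \eqref{Lf} by $\phi^2\max(f^\theta-\ep^\theta,0)$, which has compact support in $\{f>0\}$, and integrate by parts. Using Cauchy's inequality and letting $\ep\to0$, we get
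\[
\int_{\{f>0\}}\phi^2f^{p-3+\theta}|\nabla f|^2\,dx\le c\int f^{p-1+\theta}|\nabla\phi|^2\,dx<\infty .
\]
Since $f^{p-1-\theta}$ is locally bounded, the function $f^{p-2}|\nabla f|1_{\{f>0\}}$ is locally integrable in $O$.

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Use $\phi\chi(f/\ep)$ as a test function in \eqref{eq}. The term in which $\chi$ is differentiated is bounded by
\[
c\int_{\{\ep<f<2\ep\}}|\phi|\,f^{p-2}|\nabla f|\,dx,
\]
which tends to $0$ with $\ep$. In the limit we obtain
\[
\int_{\{f>0\}}\phi\,d\mu=-\int\lan A(\nabla u),\nabla\phi\ran\,dx=\int\phi\,d\mu .
\]
This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We may assume $\|\nabla u\|_\infty=1$. By Theorem \ref{T1} there is a regular point $y$ with $f(y)>1-\sigma$. Proposition \ref{P2} applies for every $r$, so all points are regular. Hence $\supp\mu$ is either empty or a closed, smoothly embedded hypersurface.

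As $\R^n$ is simply connected, there is a locally constant function $s:\R^n\setminus\supp\mu\to\{\pm1\}$ which changes sign across this hypersurface. Near every point, $s\nabla u$ is the gradient of a $p$-harmonic function. So $s\nabla u=\nabla h$ for a $p$-harmonic function $h$ on $\R^n$. Its gradient is bounded, hence equal to a constant unit vector $e$. Thus $\nabla u=\pm e$ a.e., and $u$ is flat after a rotation.
\end{proof}

\subsection{Proof of Corollary \ref{C1}}

Let $p=2$, and let $\mu\neq0$ satisfy \eqref{growth} and \eqref{refl}. We shall construct a Lipschitz stationary function with Riesz measure $\mu$.

Choose $a_n$ so that $\dv(a_nK)$ is the unit mass at $0$. Let $\mu_R=\mu|_{B(0,R)}$, and let $U_R$ be a potential with $\nabla U_R=a_nK*\mu_R$. For $\phi\in C_0^\infty(\R^n)$ we have
\begin{equation}\label{sym}
-\int T(\nabla U_R)\nabla\phi\,dx=\frac{a_n}2\iint K(x-y)(\phi(x)-\phi(y))\,d\mu_R(x)\,d\mu_R(y).
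\end{equation}
For a smooth density both sides equal $\int\phi\nabla U_R\,d\mu_R$. The general case follows by mollification, since the integrand on the right is $O(|x-y|^{2-n})$ and \eqref{growth} holds.

By \eqref{growth}, there are constant vectors $z_R$ such that $\nabla U_R-z_R$ converges in $L^2_{\rm loc}$ to
\[
\nabla U(x)=a_n\int\big[K(x-y)-K(-y)1_{\{|y|>1\}}\big]\,d\mu(y),
\]
and $\Delta U=\mu$. For any $v\in W^{1,2}_{\rm loc}$ and any constant $z$,
\begin{equation}\label{shift}
\dv T(\nabla v-z)=\dv T(\nabla v)-z\,\Delta v .
\end{equation}
From \eqref{refl}, \eqref{sym} and \eqref{shift} we see that $\dv T(\nabla U)$ annihilates every $\phi$ with $\int\phi\,d\mu=0$. It therefore equals $V\mu$ for a constant vector $V$. By \eqref{shift}, the function $u=U-\lan V,\cdot\ran$ satisfies \eqref{eq} and \eqref{stat}.

It remains to bound $\nabla u$. This is the Cotlar type lemma of \cite{JN1}, and we include a short proof. Define $B_t,z_t,E(t)$ about an arbitrary center $y$ as in Lemma \ref{collapse}. Splitting $\mu$ into its parts inside and outside $B_{2t}$ and using \eqref{growth}, we get
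\begin{equation}\label{bmo}
E(t)\le c\La^2\quad\text{for all }y\text{ and }t .
\end{equation}

For $p=2$ the tensor $S$ is exactly quadratic, so \eqref{force} holds without any Lipschitz bound. If $h$ is the harmonic replacement of $u$ in $B_{t/2}$, then $h-u$ is the Green potential of $\mu$. By \eqref{growth} it is at most $c\La t$. The proof of \eqref{decay0} therefore gives
\[
E(\ka t)\le c\big(\ka^2+\ka^{-n}\La/|z_t|\big)E(t).
\]
Suppose that $|z_t|\ge c_0\La$, where $c_0=c_0(n)$ is large. By \eqref{bmo}, the mean of $\nabla u$ over each ball of radius $t/2$ centered in $B_{t/2}$ differs from $z_t$ by at most $c\La$. Starting from these balls, iterate the last inequality as in Lemma \ref{collapse}. The means change by at most $c\La$ in total, so they stay large, and we conclude as before that $\mu(B_{t/2})=0$.

Thus $|z_t|<c_0\La$ whenever $B_{t/2}$ meets $\supp\mu$. This bounds $\nabla u$ at its Lebesgue points in $\supp\mu$. If $y$ is at distance $d>0$ from $\supp\mu$, then the mean value property and \eqref{bmo} give
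\[
|\nabla u(y)|=|z_d|\le|z_{4d}|+c\La\le c\La .
\]
So $u$ is Lipschitz on $\R^n$. It is not affine, since $\mu\ne0$. By Theorem \ref{T2}, $u=a|\lan x,e\ran-d|+b$, and $\mu=\Delta u$ is $2a$ times $H^{n-1}$ on the hyperplane $\lan x,e\ran=d$. \qed

\section{Closing Remarks}\label{S4}

For $p=2$ the function $u=|\mathrm{Re}\,(x_1+ix_2)^{3/2}|$ is stationary in $\R^n$. Its Riesz measure lives on three half hyperplanes, and $\mu(B(0,r))$ is a multiple of $r^{n-1/2}$. So singular points do occur in Theorem \ref{T1}, and the bound on the gradient cannot be dropped from Theorem \ref{T2}. The sign of $\mu$ is also needed in Theorem \ref{T2}, since every function of $x_n$ with slopes $\pm1$ satisfies \eqref{stat}.

By Theorem \ref{T1}(a), the inequality of \cite{ALV} extends to stationary functions. If $p\ge n$, then $\max(\log f,\eta)$ is a weak subsolution of $L$ in all of $O$ for each real $\eta$, including across $\supp\mu$.

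Three questions are not answered here. First, does every solution of \eqref{eq} and \eqref{stat} in $W^{1,p}_{\rm loc}$ have locally bounded gradient? We assumed this in Theorems \ref{T1} and \ref{T2}, and derived it from \eqref{growth} when $p=2$. Second, does the singular set have dimension at most $n-2$, as it does in the example above? We have shown only that the gradient vanishes on it and that it carries no mass. Third, is there an analogue of Corollary \ref{C1} for integers $1<s<n-1$? Our argument depends on the subsolution \eqref{Lf}, and we know of no substitute for it in higher codimension.

\end{document}
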